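# Bosons in a cubic lattice with random impurities: Proof that disorder turns a Mott insulator into a condensate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that disorder can create long-range phase coherence in the nearest-neighbor Bose–Hubbard model in three dimensions. The filling is any integer, and a small fraction $p$ of the sites, chosen independently, have their energy shifted by $\Delta$. At weak tunneling the ground state is a Mott insulator if $|\Delta|$ is below the interaction $U$. If $|\Delta|>U$ and $\Delta/U$ is not an integer, it has a Bose–Einstein condensate whose disorder-averaged density is of order $p$ in the thermodynamic limit. Switching off either the disorder or the interaction destroys this coherence.

---

Repulsion and randomness can each turn lattice bosons into an insulator [1], but their effects need not add. Monte Carlo simulations find that disorder can drive a Mott insulator into a superfluid [2]. An early optical-lattice experiment saw no such effect [3], while a recent experiment on a small array of superconducting qutrits reports evidence for it [4]. Zhou and Das Sarma [5] traced the effect to resonances at a level mismatch $U$. By diagonalizing a randomly tilted double well they found that "two negatives make a positive," and they left long-range order on a lattice open. Two-valued disorder has also been studied numerically and in mean-field theory [6].

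The closest rigorous result we know is that of Dorlas, Pastur and Zagrebnov [7]. They showed that a two-valued random potential can restore condensation at integer filling when the hopping has infinite range. Reflection positivity treats nearest-neighbor hopping [8], but needs symmetries that disorder breaks. Condensation among random obstacles has been proved for interactions that are scaled to zero with the volume [9]. A proof for the dilute hard-sphere gas without disorder was announced recently [10]. Here we prove disorder-induced condensation with nearest-neighbor hopping, unbounded occupation numbers, and all couplings fixed as the volume grows.

On a cube $\Lambda\subset\mathbb Z^3$ of $V$ sites, consider

$$H=-t\sum_{\langle xy\rangle}(b_x^\dagger b_y+b_y^\dagger b_x)+\frac U2\sum_x n_x(n_x-1)+\sum_x\epsilon_xn_x ,\qquad t>0. \tag{1}$$

Each site is independently an *impurity* ($\epsilon_x=\Delta$) with probability $p$, and otherwise a *host* site ($\epsilon_x=0$). Let $I$ be the set of impurities and $E_N$ the $N$-particle ground energy. Fix an integer $m\ge1$, and let $\Psi$ be the unique, positive ground state with $N=mV$. The lattice analog of the coherence in Ref. [5] is the condensate density

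$$\mathcal C=V^{-2}\sum_{x,y}\langle\Psi,b_x^\dagger b_y\Psi\rangle .$$

An overline denotes the disorder average.

**Theorem.**

(a) *If $U-|\Delta|>12(2m+1)t$, then for every realization of the disorder the charge gap $E_{mV+1}+E_{mV-1}-2E_{mV}$ is at least $U-|\Delta|-12(2m+1)t$, and $\mathcal C=O(1/V)$.*

(b) *If $U=0$, $\Delta\neq0$ and $0<p<1$, then $\overline{\mathcal C}\to0$ as $V\to\infty$.*

(c) *Let $\Delta=rU$, where $|r|>1$ and $r$ is not an integer. There are $p_0,c,C>0$, depending only on $m$ and $r$, such that for each $0<p<p_0$ and all sufficiently large $U/t$,*

$$cp\le\liminf_{V\to\infty}\overline{\mathcal C}\le\limsup_{V\to\infty}\overline{\mathcal C}\le Cp .$$

Part (c) is the main result. With (a), it places the onset of condensation at exactly $|\Delta|=U$ in the limit $t/U\to0$, which is the first resonance of the double well.

The proof answers four questions. **Q1**: Can interaction alone, disorder alone, or a mismatch below $U$ produce coherence? **Q2**: Above $U$, impurities release particles or holes into the host. These are comparable in number to the scatterers, so is their repulsion strong enough to spread them through the sample? **Q3**: Can their world lines be reconnected locally? **Q4**: Does local reconnection imply long-range order?

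The overall scheme of local particle counts, replaced trajectories, and a second moment over random routes with detours is the one used in Ref. [10]. Averaging over routes goes back to Refs. [11,12]. We use no theorem of Ref. [10]. The additional ingredients here are the control of the impurities and of the Mott background, an exact reduction to uniform matchings, and a second moment for two opposite currents.

**The answer to Q1**: They cannot. We first record a fact that lets us introduce a chemical potential.

**Lemma 1.** *For $U\geq0$, $E_N$ is convex in $N$.*

*Proof.* Represent states by polynomials, with $b_x^\dagger=z_x$ and $b_x=\partial/\partial z_x$. A polynomial is *stable* if it has no zero with all $\operatorname{Im}z_x>0$. The hopping semigroup substitutes an invertible nonnegative matrix into the variables, so it preserves stability.

The on-site semigroup multiplies $z_x^n$ by $e^{-an^2+a'n}$ with $a\ge0$. By Laguerre's theorem this maps $(1+z)^k$ to a polynomial with only negative zeros. It therefore maps $(z+w)^k$ to a stable polynomial. A linear map with this property preserves stability on polynomials of degree at most $k$ in $z$, also when further variables are present [13].

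By the Trotter formula and Hurwitz's theorem, $e^{-sH}(1+\sum_x z_x)^k$ is stable. Setting all $z_x=z$ gives a real-rooted polynomial $\sum_N c_N(s)z^N$, so $c_N^2\ge c_{N-1}c_{N+1}$. By the Perron–Frobenius theorem, $-s^{-1}\ln c_N(s)\to E_N$ for $N\le k$. ∎

*Proof of (a).* Related results are in Ref. [14]. Let $L_x=\sum_{n\ge1}s_n\sqrt n\,|n-1\rangle\langle n|_x$, with $s_n=1$ for $n\le m$ and $s_n=-1$ otherwise. Then $[b_x^\dagger,L_x]$ is diagonal and at most $2m+1$, and $[b_x,L_x]$ has nonpositive entries. Put

$$g(\mu)=\min_x\min\{\mu-\epsilon_x-(m-1)U,\ mU+\epsilon_x-\mu\}.$$

Entry by entry in the occupation basis,

$$[H-\mu\hat N,L_x]\ge g(\mu)\,b_x-(2m+1)t\sum_{y\sim x}b_y .$$

Take $\mu=E_N-E_{N-1}$ and evaluate between the positive ground states with $N-1$ and $N$ particles. The left side vanishes. At a site maximizing the matrix element of $b_x$ we obtain $g(E_N-E_{N-1})\le6(2m+1)t$.

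Thus, for all hopping strengths up to $t$, no addition energy lies in the interval $\{g>6(2m+1)t\}$. Its length is $\gamma_0=U-|\Delta|-12(2m+1)t$. At zero hopping, the addition energies for $N=mV$ and $N=mV+1$ lie on opposite sides of it. By continuity they remain there, which proves the gap.

Now put $\mu$ at the center of the interval and $b=\sum_xb_x$. Then

$$\tfrac12\gamma_0\|b\Psi\|^2\le\langle[b,[H-\mu\hat N,b^\dagger]]\rangle\le\sum_x(2U\langle n_x\rangle+\epsilon_x-\mu)=O(V).\qquad∎$$

*Proof of (b).* Here $\mathcal C=m(\sum_x f_x)^2/V$, where $f$ is the normalized one-particle ground state. Let $\Delta>0$. Arbitrarily large impurity-free cubes occur as $V\to\infty$, so $t\|\nabla f\|^2+\Delta\sum_{x\in I}f_x^2\to0$ in probability. The weight of $f^2$ within any fixed distance $R$ of $I$ therefore tends to zero. The fraction of the remaining sites is arbitrarily small for large $R$, and Cauchy–Schwarz gives the claim. For $\Delta<0$, exchange host and impurity sites. ∎

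**The answer to Q2**: It is. We show that the chemical potential lies above the band edge of a typical region. From now on we assume the hypotheses of (c).

Let $\varsigma=\operatorname{sgn}r$. For $r>1$ put $\mu_0=mU$ and $k_*=\min(\lfloor r\rfloor,m)$, and choose units with $(m+1)t=1$. For $r<-1$ put $\mu_0=(m-1)U$ and $k_*=\lfloor|r|\rfloor$, and choose $mt=1$.

The *reference* occupation is $m$ on host sites and $m-\varsigma k_*$ on impurities. Its total is $N_0=mV-\varsigma k_*|I|$. A host site with occupation $m+\varsigma$ holds a *carrier*. Any other departure from the reference occupation is a *defect*.

Set $a_x=|m\rangle\langle m+\varsigma|_x$ on host sites and $a_x=0$ elsewhere in $\mathbb Z^3$. Let $d_x=a_x^\dagger a_x$, let $q_x$ be the indicator of a defect, and put $Q_x=(1+n_x)q_x$. For $x\ne y$ write

$$t(b_x^\dagger b_y+b_y^\dagger b_x)=a_x^\dagger a_y+a_y^\dagger a_x+R_{xy}.$$

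The entries of $R_{xy}$ are nonnegative. Each nonzero entry has a defect at $x$ or $y$ in its initial or final state. Cauchy–Schwarz gives the operator bound

$$R_{xy}\le C\eta+C\eta^{-1}(Q_x+Q_y),\qquad0<\eta\le1. \tag{2}$$

For $\mu=\mu_0-\varsigma(6-\nu)$, the operator $H-\mu\hat N$ equals, up to a constant,

$$K=\sum_{\langle xy\rangle\subset\mathbb Z^3}(a_x-a_y)^\dagger(a_x-a_y)-\nu\sum_xd_x+\sum_xW_x-\sum_{\langle xy\rangle\subset\Lambda}R_{xy}. \tag{3}$$

Here $W_x$ is diagonal and supported on defects. Since $r$ is not an integer, $W_x\ge cUQ_x$ for $|\nu|\le1$ and large $U$.

Let $F(j)$ be the ground energy of (3) at $\nu=0$ with $N_0+\varsigma j$ particles. We choose $\nu=F(k_*|I|)-F(k_*|I|-1)$. By Lemma 1, $\Psi$ then minimizes $K$ on the whole Fock space. Call its energy $E$.

We use the scales

$$\xi=p^{-1/2},\quad\tau=\xi^2,\quad\ell=\lfloor\delta\xi\rfloor,\quad T=\ell^2,\quad B=\lceil L/\delta\rceil\ell,\quad\theta=(4B/\ell+2)T .$$

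Tile space by *blocks* of side $B$, each divided into *boxes* of side $\ell$. Divide $[0,\theta]$ into *slabs* of duration $T$. Distances are in the maximum norm.

Parameters are chosen in this order: $L$ large and absolute, $\delta$ small, a further parameter $M$ large, $p$ small, $U$ large, and finally $V$ large. In particular $\theta=O(\delta\tau)\le\tau/2$. Constants $c,C$ depend only on $m$ and $r$, unless a further parameter is shown as a subscript. The symbol $o(1)$ refers to $U\to\infty$ at fixed $p$, uniformly in $V$.

A *walk* is the random walk generated by the lattice Laplacian $\nabla^2$. Its kernel is $h_s(x,y)$, and $P_X$ is its law when started uniformly in the block $X$. We use the standard bounds

$$h_s(x,y)\le C\xi^{-3}e^{-|x-y|/\xi}\quad(\tau/2\le s\le\tau),\qquad h_T(x,y)\ge c_0\ell^{-3}, \tag{4}$$

the second for $x,y$ in equal or adjacent boxes. Let $\sigma^{-1}=\int_0^\infty h_s(0,0)\,ds$.

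We begin with a version of the cell method [15]. Take a cubic *cell* of side $l$ and a subset $\mathcal A$. Let $e(n,\mathcal A)$ be the lowest Neumann kinetic energy per particle among $n$-particle functions that vanish when two particles coincide or one lies in $\mathcal A$. It is nondecreasing in $\mathcal A$. Freezing one coordinate shows that it is nondecreasing in $n$. The part of the first sum in (3) inside a cell is at least $n\,e(n,I\cap\text{cell})$, where $n$ counts the carriers there, because defects only add constraints.

**Lemma 2.** *Fix $n$, $k$ and $\eta>0$, and let $\mathcal A$ be a uniformly random $k$-point set. Then $l^3e(n,\mathcal A)\ge\sigma(k+n-1)-\eta$ with probability tending to one as $l\to\infty$.*

*Proof.* Let $g_l$ be the inverse of the Neumann operator $-\nabla^2$ on functions of mean zero. Suppose $f$ vanishes on a nonempty set $\mathcal A'$. Cauchy–Schwarz bounds the mean of $f$, and the Poincaré inequality bounds the remainder. This gives

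$$\|f\|^2\le\Big(l^3|\mathcal A'|^{-2}\sum_{x,y\in\mathcal A'}g_l(x,y)+Cl^2\Big)\|\nabla f\|^2 .$$

The Neumann heat kernel differs from $l^{-3}$ by at most $C(1+s)^{-3/2}$. Dominated convergence gives $g_l(x,x)\to1/\sigma$ and $g_l(x,y)\to0$ in probability for independent uniform points.

If $l^3e$ stays bounded, the spectral gap $cl^{-2}$ forces the minimizer to converge in norm to a constant. Its coordinates are then asymptotically uniform. Apply the displayed inequality to each coordinate, with $\mathcal A'$ consisting of $\mathcal A$ and the other $n-1$ particles. ∎

**Lemma 3.** (i) *There is a disorder event $\mathcal G$, of probability tending to one as $V\to\infty$, on which $\frac32\sigma p\le\nu\le Cp$.*

(ii) *Call a block* typical *if the lowest Dirichlet eigenvalue of $-\nabla^2$ on the host sites of its central third is at most $\frac98\sigma p$. A block is typical with probability tending to one as $p\to0$.*

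*Proof.* (i) Use cells of side $l=\lfloor(4/p)^{1/3}\rfloor$, and put $\lambda=3\sigma p$. We have $|\varsigma(\hat N-N_0)-\sum d_x|\le C\sum Q_x$. By (2) with $\eta$ of order $1/U$,

$$F(j)-\lambda j\ge\sum_{\rm cells}\min_{n\ge0}n\,[e(n,I\cap\text{cell})-\lambda]-CV/U-C_pV^{2/3}.$$

By Lemma 2 and monotonicity, values $n\ge14$ contribute nothing negative. For a cell with $k$ impurities the minimum is therefore at least $-\sigma p(13-k)^2/16$, up to an error that is $O(p)$ always and $o(p)$ in probability as $p\to0$.

The law of $k$ tends to a Poisson law of mean 4, under which $(13-k)^2$ has mean 85. There are asymptotically $pV/4$ cells, and $3-85/64>3/2$. The law of large numbers thus gives $F(|I|)\ge\frac32\sigma p|I|$ with probability tending to one. Since $F(0)\le0$, convexity gives $\nu\ge\frac32\sigma p$.

The uniform superposition of defect-free configurations with $2k_*|I|$ carriers has energy at most $Cp^2V$, when $|I|\le2pV$ and $V$ is large. Convexity now gives $\nu\le Cp$.

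(ii) We follow Kac [16]. Choose $L$ so that the impurity-free Dirichlet eigenvalue $e_0$ is at most $\sigma p/16$. In its eigenfunction, the expectation of the time-$\tau$ semigroup with impurities is $e^{-\tau e_0}Z$. Here $Z$ is the probability of avoiding $I$ under a path law whose density relative to $P_X$ is at most $C$.

The number of sites visited by a walk, divided by $\tau$, tends to $\sigma$ in probability [16]. Two independent walks share on average at most $C\tau^2/B^3\ll\tau$ sites. Since $p\tau=1$, we get $\overline Z\to e^{-\sigma}$ and $\overline{Z^2}\to e^{-2\sigma}$. The eigenvalue is at most $e_0-p\ln Z$, which proves the claim. ∎

From now on we condition on $\mathcal G$. To obtain probability estimates, we need local bounds for a family of perturbed Hamiltonians,

$$K'=K+\sum_x(u_xd_x-v_xq_x)-\sum_{\langle xy\rangle}\big[u_{xy}(a_x^\dagger a_y+a_y^\dagger a_x)+v_{xy}R_{xy}\big].$$

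Here $|u_x|\le Ap$, $0\le u_{xy}\le Ap$ and $0\le v_x,v_{xy}\le U^{1/4}$, with $A$ fixed. Let $\Phi\ge0$ be a ground state of $K'$ with definite particle number. The variational principle gives the operator inequality

$$K'-E\ge\langle K'-K\rangle_\Phi . \tag{5}$$

**Lemma 4.** *The following hold in the state $\Phi$.*

(i) *$\langle Q_x\rangle\le CU^{-3/4}$ and $\langle R_{xy}\rangle\le CU^{-3/8}$.*

(ii) *$\langle d_x\rangle\le C_Ap$.*

(iii) *If the only perturbation is $0\le u_x\le\sigma p/8$, then on average at least $c\xi$ carriers lie within distance one of the central third of any typical block.*

*Proof.* (i) Resetting site $x$ to its reference occupation cannot lower the energy. Hence $cU\langle Q_x\rangle\le CU^{1/4}(1+\max_y\langle Q_y\rangle)$. Maximize over $x$ and then use (2).

(ii) Put $\rho_x=\langle d_x\rangle$ and $\mathcal T_x=\sum_{y\sim x}\|(a_x-a_y)\Phi\|^2$. Removing a carrier cannot lower the energy, so $\langle a_x^\dagger[K',a_x]\rangle\ge0$. By positivity of $\Phi$ and (i), the $R$ terms contribute at most $o(1)$. Thus

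$$(6-\nu+u_x)\rho_x\le\sum_{y\sim x}(1+u_{xy})\langle a_x^\dagger a_y\rangle+o(1).$$

Using $2\langle a_x^\dagger a_y\rangle=\rho_x+\rho_y-\|(a_x-a_y)\Phi\|^2\geq0$, we find on all of $\mathbb Z^3$ that

$$\mathcal T_x-\nabla^2\rho_x\le C_Ap\rho_x+o(1). \tag{6}$$

Fix $z$ and let $\chi_x=e^{-\|x-z\|_1/3\xi}$. Since $\nabla^2\chi\le Cp\chi$, summation gives $\sum\chi\mathcal T\le C_Ap\sum\chi\rho+o(1)$.

For any fixed $A'$, Lemma 2 and monotonicity bound the kinetic energy in a cell below by $A'p(n-C_{A'})$. The weight $\chi$ varies by less than a factor of two in a cell. Choosing $A'$ large therefore gives $\sum\chi\rho\le C_Ap\xi^3$.

Finally, (6) implies $\rho_z\le C_A\sum_xh_\tau(z,x)\rho_x+o(1)$. By (4) this is at most $C_Ap$.

(iii) Let $f\ge0$ be the normalized eigenfunction in Lemma 3(ii). Its eigenvalue equation and (4) give $f^2\le C\xi^{-3}$. Define a trial state by

$$\Phi'(\zeta)^2=\sum_{x\text{ a carrier of }\zeta}f_x^2\,\Phi(\zeta^x)^2,$$

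where $\zeta^x$ is the configuration $\zeta$ with that carrier removed. Let $\Pi_x$ project onto $n_x=m$. Applying Cauchy–Schwarz to each hopping term gives

$$0\le\langle\Phi',(K'-E')\Phi'\rangle\le\sum_xf_x^2\big[\langle\Pi_x(K'-E')\Pi_x\rangle+6-\nu+u_x\big]-2\sum_{\langle xy\rangle}f_xf_y\langle\Pi_x\Pi_y\rangle ,$$

where $E'$ is the ground energy of $K'$.

Because $(K'-E')\Phi=0$, the first expectation in the bracket involves only hops at $x$. It is at most $\sum_{y\sim x}(\rho_x+\rho_y)+o(1)$. Also $\langle\Pi_x\Pi_y\rangle\ge1-\rho_x-\rho_y-o(1)$ on host sites. Hence

$$0\le\big(\tfrac98+\tfrac18-\tfrac32\big)\sigma p+C\xi^{-3}\sum\rho_x+o(1),$$

with the sum over the stated region. Since $p\xi^3=\xi$, the claim follows. ∎

**The answer to Q3**: They can, outside a sparse set of blocks. Expanding $e^{-s(K-E)}$ in the hopping gives a stationary probability law on occupation histories. The weight of a history is the product of $\Psi$ at its two ends, its hopping amplitudes, and $\exp[-\int(K_{\rm diag}-E)\,ds]$. The symbols $\mathbb P$ and $\mathbb E$ include the disorder, the history, and all auxiliary randomness introduced below.

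A *line* on a time interval is a trajectory that always sits on a carrier and whose jumps are hops of the history. Distinct lines on the same interval never meet. Deleting a line restores the reference occupation along it. Conversely, a trajectory can be inserted if it stays on host sites of occupation $m$. By (3), insertion for a time $s$ multiplies the weight by $e^{\nu s}$ times the law of the walk. Neither operation affects other lines.

A random set $D$ of blocks is *sparse* if

$$\mathbb P(S\subset D)\le\varepsilon^{|S|}\quad\text{for all }S,$$

where $\varepsilon$ can be made arbitrarily small by the choice of $M,p,U$, uniformly in large $V$. A union of $n$ such sets has parameter at most $n\varepsilon^{1/n}$. In particular, bounded neighborhoods of sparse sets are sparse. Unlikely events with a finite range of dependence also give sparse sets, and conditioning on $\mathcal G$ at most doubles $\varepsilon$.

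We need these estimates only in and near the cube $\mathfrak B$ of blocks at distance at least $\xi^2$ from $\partial\Lambda$.

The *core* of a block consists of the sites within $B/4+1$ of its central third. It lies at distance at least $B/20$ from the block boundary. The *activity* of a box in a slab is its time-integrated carrier number plus the number of carrier hops ending in it.

**Lemma 5.** *For suitable $C_0,c_1,C$, the following sets of blocks are sparse.*

(i) *Blocks with a defect at some time in $[-\tau,\tau]$. Here $\varepsilon=o(1)$.*

(ii) *Blocks containing a box with more than $2p\ell^3$ impurities, or with activity above $Cp\ell^3T$ in some slab.*

(iii) *Blocks with more than $C_0\xi$ carriers at a given time. Here $\varepsilon=e^{-\xi}$.*

(iv) *Blocks with fewer than $c_1\xi$ carriers in the core at time $0$.*

(v) *Blocks with a carrier at time $0$ whose line, followed forward or backward, travels a distance $\xi\ln\xi$ within time $\tau$.*

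*Proof.* (i) Take $v_x=v_{xy}=v=U^{1/4}$ on the sites of $S$ and on the bonds touching them. By (5) and Lemma 4(i),

$$\mathbb E\Big[e^{v\int\sum q_x}(1+v)^{\#\text{ of }R\text{-hops on these bonds}}\Big]\le e^{o(1)|S|}.$$

A defect either lasts for the whole interval or takes part in an $R$-hop. On the event in question the integrand is therefore at least $v^{|S|/2}$.

(ii) The impurity bound is binomial. For a union $\Omega$ of boxes, take $u_x=-p$ on $\Omega$ and $u_{xy}=p$ on the bonds touching it. By (5) and Lemma 4(ii), the total activity $\mathcal Y$ in one slab satisfies $\mathbb Ee^{p\mathcal Y/2}\le e^{Cp^2T|\Omega|}$. Apply Markov's inequality. The number of boxes per block and of slabs is independent of $p$, while $p^2\ell^3T\to\infty$.

(iii), (iv) Let $\varphi_x=(1-4\operatorname{dist}(x,\Omega)/B)_+^2$ and $N_\varphi=\sum\varphi_xd_x$. For (iii), $\Omega$ is the union of the blocks in $S$. For (iv) we may assume that these blocks are typical, and $\Omega$ is the union of the regions in Lemma 4(iii).

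Write $\langle\cdot\rangle_s$ for the normalized state $e^{sN_\varphi}\Psi$, with $|s|\le1$. The ground-state equation expresses $\langle K-E\rangle_s$ as the expectation of the hopping matrix, with each entry multiplied by $\cosh(s\,\delta N_\varphi)-1$. Here $\delta N_\varphi$ is the change in $N_\varphi$ under the hop. On bonds, $(\varphi_x-\varphi_y)^2\le Cp(\min(\varphi_x,\varphi_y)+p)$.

The $R$-hops contribute at most $C\sum\langle R_{xy}\rangle_s$, summed over bonds touching the support of $\varphi$. This can be absorbed, since (5) gives $K-E\ge U^{1/4}\sum R_{xy}-o(1)|S|$. Hence

$$\langle K-E\rangle_s\le Cs^2p\,(\langle N_\varphi\rangle_s+\xi|S|)+o(1)|S|. \tag{7}$$

In the two cases, (5) and Lemma 4 give respectively

$$K-E\ge Ap\,(N_\varphi-C_A\xi|S|),\qquad K-E\ge\tfrac18\sigma p\,(c\xi|S|-N_\varphi).$$

Combining the first with (7), for large $A$, yields $\langle N_\varphi\rangle_1\le C\xi|S|$. The second yields $\langle N_\varphi\rangle_s\ge c\xi|S|$ for a small fixed $s<0$. Convexity gives $\ln\langle e^{2sN_\varphi}\rangle_0\le2s\langle N_\varphi\rangle_s$. Markov's inequality proves both claims.

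(v) Treat each time direction separately. Delete one such line from each block, up to the first time it has traveled $\xi\ln\xi$. For fixed deleted trajectories, the remaining weight is at most an expectation in $\Psi$ of a product of the contractions $a_x$, $a_y^\dagger$ and $e^{-s(K-E)}$. The probability is thus at most $(CB^3e^{\nu\tau}e^{-c\ln^2\xi})^{|S|}$. ∎

Call a block *tame* if it avoids (v), and all blocks within distance $2\xi\ln\xi$ avoid (i), as well as (iii) at times $0,\pm\tau$. The rates in (i) and (iii) show that non-tame blocks are sparse. Every carrier in a tame block at time $0$ lies on a line spanning $[-\tau,\tau]$.

Now *select* each line on $[0,\theta]$ independently with probability $\alpha=M/\xi$. The next lemma says that selected lines rarely do what a walk rarely does.

**Lemma 6.** *Let $X_1,\dots,X_n$ be blocks, with repetitions allowed. Let $F_i$ be a property of a trajectory $\gamma_i$. It may depend on the history and selections on $[0,\theta]$ that remain after deleting $\gamma_1,\dots,\gamma_n$. Suppose $P_{X_i}(F_i)\le f$ for every remainder. Count the tuples of distinct selected lines such that $\gamma_i$ starts in $X_i$ and has property $F_i$. The expectation of this count, restricted to the event that all $X_i$ are tame, is at most $(CM\sqrt f)^n$.*

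*Proof.* Extend the lines to $[-\tau,\tau]$ and delete them. Fix the blocks $Y_i,Y_i'$ containing their endpoints at times $\mp\tau$, and drop all avoidance constraints. Since $e^{|\gamma(\theta)-\gamma(0)|/\xi}$ has a bounded second moment, (4) and Cauchy–Schwarz bound the weight of line $i$, for fixed endpoints, by

$$C\alpha B^3\sqrt f\;\xi^{-6}\,e^{-[\operatorname{dist}(X_i,Y_i)+\operatorname{dist}(X_i,Y_i')]/\xi}.$$

Summing over endpoints and remainders applies $a(Y)=\sum_{x\in Y}a_x$ to $\Psi$ once per line at each end, with the contraction $e^{-2\tau(K-E)}$ in between. Tameness lets us first project $\Psi$ onto configurations with at most $C_0\xi$ carriers in each endpoint block. On this subspace, which the $a(Y)$ preserve, $\|a(Y)\|^2\le C_0\xi B^3$. Summing over $Y_i,Y_i'$ proves the bound. ∎

Let $X^+$ be the cube of $5^3$ blocks centered at $X$. A selected line starting in $X$ is *active* if it stays in $X^+$ and makes at most $7\theta$ jumps. The *background* is the history with all active lines deleted.

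Fix $R_0$ so that a walk moves farther than $R_0\ell$ within a slab with probability at most $c_0/16$. A site at a slab boundary is *forward safe* if, with probability at least $1-c_0/8$, a walk from it stays within $R_0\ell$ and can be inserted in the background during the next slab. Define *backward safe* by time reversal.

A block $X$ is *clear* if, in every box of $X$ and of its six neighbors, the fraction of unsafe sites of either kind is at most $C_1\delta^2$ for every slab.

Non-clear blocks are sparse for a suitable $C_1$. To see this, start one walk at every site of $\mathbb Z^3$. Counting measure is stationary, so the expected number that meet a given collection of moving obstacles is at most

$$\#\{\text{initial obstacles}\}+\#\{\text{obstacle arrivals at sites}\}+6\int\#\{\text{obstacles}\}\,ds. \tag{8}$$

Away from the sets in Lemma 5(i,ii), this is at most $Cp\ell^3T\le C\delta^2\ell^3$ for the impurities and carriers within $R_0\ell$ of a box. Markov's inequality bounds the number of unsafe sites.

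A pair $(x,y)$ is *admissible* if:

- $x$ lies in a clear block $X$ and is forward safe at time $0$;
- $y$ lies in $X$ or one of its six neighbors and is backward safe at time $\theta$.

Let $h(x,y)$ be the walk weight of trajectories from $x$ to $y$ that can be inserted in the background, stay in $X^+$, and make at most $7\theta$ jumps. For admissible pairs,

$$\kappa\xi^{-3}\le h(x,y)\le C_\delta\xi^{-3},\qquad\kappa=\kappa(\delta)>0. \tag{9}$$

The upper bound is the free heat-kernel bound. For the lower bound, a safe site loses mass at most $c_0/8$ in one slab. By (4), its constrained kernel is at least $c_0/2\ell^3$ on three quarters of its own box and of each adjacent box. For small $\delta$, it therefore reaches a forward-safe site of any such box with probability at least $c_0/4$.

Use the first $4B/\ell$ slabs to reach the box of $y$ in this way. In the last two slabs, the forward kernel and the backward kernel from $y$ are both at least $c_0/2\ell^3$ on half of that box. The jump restriction removes weight at most $e^{-c\theta}$. This proves (9).

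Now *mark* each active line with admissible endpoints independently, with probability $\kappa\xi^{-3}/h(x,y)$. A marked line then has total weight

$$w_0=\alpha e^{\nu\theta}\kappa\xi^{-3}\le C_{\delta,M}\,\xi^{-4}, \tag{10}$$

whatever its endpoints. Let $\mathsf Q_{xy}$ be the normalized law of the trajectories counted by $h(x,y)$.

The marked lines match their starting points to their end points. For a matched pair, let $\gamma_{xy}$ be the actual line. For every other admissible pair of a marked start and a marked end, sample $\gamma_{xy}$ independently from $\mathsf Q_{xy}$.

Condition on the disorder, the background with its selections, the unmarked active lines, the sets of marked starts and ends, and all the $\gamma_{xy}$. Every matching carries the same factor $\prod\mathsf Q_{xy}(d\gamma_{xy})$ and the same power of $w_0$. Hence the matching is uniform among those whose trajectories avoid each other and the unmarked active lines.

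Call $X$ *open* if it is clear and no $\gamma_{xy}$ with $x\in X$ meets an unmarked active line, or a $\gamma_{x'y'}$ with $x'\ne x$ and $y'\ne y$. Condition also on the matched pairs that start in non-open blocks, and call all this information $\mathcal F$. The remaining matching has no collision constraint.

Let $j_{XY}$ count its pairs from an open block $X$ to an equal or neighboring block $Y$. The row sums $\mathbf s$ and column sums $\mathbf e$ are fixed by $\mathcal F$. The number of matchings with given $j$ is $w(j)\prod s_X!\prod e_Y!$, where $w(j)=\prod1/j_{XY}!$. Therefore

$$\mathbb P(j\mid\mathcal F)=\frac{w(j)}{W(\mathbf s,\mathbf e)}, \tag{11}$$

where $W(\mathbf s,\mathbf e)$ sums $w$ over nonnegative arrays with these row and column sums.

Put $n_*=\lfloor\sqrt M\rfloor$. Let $D(j)\subset\mathfrak B$ consist of the blocks $X$ that are not open or have some $j_{XY}<n_*$. Define $D^+(j)$ in the same way with threshold $n_*+3$.

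**Lemma 7.** *For sufficiently small fixed $\delta$, the set $D^+(j)$ is sparse.*

*Proof.* By Lemma 5 and binomial estimates, outside a sparse set each block starts at most $2C_0M$ selected lines, and its core starts at least $c_1M/2$.

*Marked lines within a block.* Discard the selected core lines that are inactive or end outside the block. Then discard the active ones with an unsafe endpoint. Lemma 6 applies to the first class with $f=O(\theta/B^2)=O(\delta)$. In clear blocks it applies to the second with $f=O(\delta^2)$, because deleting active lines does not change the background.

Let $n=\lceil c_1M/8\rceil$. The probability that all blocks of $S$ are tame and clear and each has $n$ lines of a given class is at most $[(CM\sqrt f)^n/n!]^{|S|}$. Fix $\delta$, independently of $M$, so that this is at most $e^{-n|S|}$. At least $c_1M/4$ lines survive. By (9), outside a further sparse set at least $c_\delta M$ of them are marked.

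*Openness.* Consider the at most $CM$ active lines starting within six blocks of $X$. Call one of them *exposed* if, with probability above $\xi^{-1/2}$, a walk from its start meets some specified other one of these lines, or meets an independent walk from that line's start. Include the time-reversed condition at the ends.

Given the other lines, (8) shows that at most $CM\theta\xi^{1/2}$ endpoints cause exposure. Apply Lemma 6 with $f=CM\xi^{-1/2}$, deleting one line near each of a set of well-separated blocks. It follows that blocks with an exposed line nearby are sparse.

By (9), each half of a newly sampled $\gamma_{xy}$ has density at most $C_\delta$ relative to a walk from the corresponding endpoint. Actual lines never meet. If no nearby line is exposed, a collision preventing openness therefore has conditional probability at most $C_\delta M^4\xi^{-1/2}$. These events are conditionally independent for distant blocks, so non-open blocks are sparse.

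*Lines between blocks.* It remains to treat open neighbors $X,Y$ with $j_{XX},j_{YY}\ge c_\delta M$, $j_{YX}\le2C_0M$ and $j_{XY}<n_*+3$. Lower $j_{XX}$ and $j_{YY}$ by one, and raise $j_{XY}$ and $j_{YX}$ by one. This map is injective, preserves the row and column sums, and multiplies $w$ by

$$\frac{j_{XX}\,j_{YY}}{(j_{XY}+1)(j_{YX}+1)}\ge c_\delta\sqrt M .$$

By (11), $n$ specified disjoint pairs all have this property with probability at most $(c_\delta\sqrt M)^{-n}$. ∎

**The answer to Q4**: It does. For distinct blocks $X,Y$ in the concentric cube of half the side of $\mathfrak B$, define

$$G(X,Y)=\langle a(Y)\Psi,e^{-\theta(K-E)}a(X)\Psi\rangle=G(Y,X).$$

This is a sum over histories with one carrier removed from $X$ at time $0$ and one from $Y$ at time $\theta$. Select, mark and sample in these histories as before, adding the two removed positions to the marked starts and ends.

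For given $\mathcal F$, each matching of the remaining points that omits one start in $X$ and one end in $Y$ gives a distinct such history. Its weight is $w_0^{-1}$ times that of a complete matching. Counting matchings as in (11) gives

$$\mathbb E\,G(X,Y)\ge w_0^{-1}\,\mathbb E\,\frac{W(\mathbf s-1_X,\mathbf e-1_Y)}{W(\mathbf s,\mathbf e)}. \tag{12}$$

We shall bound this, symmetrized in $X$ and $Y$, independently of their distance.

*Random routes.* We use a variant of the unpredictable paths of Ref. [11]. Measure distance in blocks, and let the largest coordinate difference of $X$ and $Y$ be $n$, along the first axis. At level $k\in[0,n]$, define a transverse position $S(k)\in\mathbb R^2$ by adding to the straight segment the displacement

$$\sum_{i\ge1}\ \sum_{1\le u\le n/2^i-1}2^{3i/4}\,\zeta_{iu}\,\big(1-|k/2^i-u|\big)_+ .$$

The $\zeta_{iu}$ are independent and uniform on $[-1,1]^2$. The function $S$ has a bounded Lipschitz constant and stays within $Cn^{3/4}$ of the segment. Round it and join consecutive levels by shortest paths. This gives a nearest-neighbor route $\Gamma$ from $X$ to $Y$.

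For independent routes put $\mathcal I=\sum_{Z\in\Gamma_1}e^{-\operatorname{dist}(Z,\Gamma_2)}$. The Lipschitz bound gives $\mathcal I\le C\sum_ke^{-c|S_1(k)-S_2(k)|}$.

Condition on $S_2$ and on all coefficients that affect $S_1$ up to level $k$. For $k'\ge k$, let $d=\min(k'-k,n-k')$. If $d\ge4$, an unrevealed tent of width comparable to $d$ has value at least $1/2$ at $k'$. The conditional density of $S_1(k')$ is then at most $Cd^{-3/2}$. This is summable in $k'$, so the conditional mean of the sum over $k'\ge k$ is bounded. Expanding powers as ordered sums gives

$$\mathbb E\,\mathcal I^k\le k!\,C^k,\quad\text{uniformly in }X,Y. \tag{13}$$

*Detours.* Clusters of a set $D$ are formed by linking blocks at distance one. The *hull* $\mathcal H(\Gamma,D)$ consists of $\Gamma$ and all blocks within distance one of a cluster meeting $\Gamma$. The *detour* is the first self-avoiding nearest-neighbor path from $X$ to $Y$ in $(\mathcal H\cap\mathfrak B)\setminus D$, in a fixed ordering, if one exists. It depends only on $\Gamma$ and the clusters meeting it.

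For a finite cluster, the blocks at distance one that lie in the unbounded component of its complement form a nearest-neighbor connected set [17]. We can therefore go around each cluster in turn. A detour exists provided no cluster contains or encloses $X$ or $Y$, and the hull lies in $\mathfrak B$.

There are at most $C^k$ clusters of size $k$ through a given block. By Lemma 7, these two conditions hold for $D^+$ with probability arbitrarily close to one. They then hold for all its subsets.

For two routes, write $\mathcal H_i=\mathcal H(\Gamma_i,D^+)$. Link blocks of $D^+$ at distance at most two, and let $\mathcal Z_{12}$ be the union of the resulting components that come within distance one of both routes. Then

$$D^+\cap\mathcal H_1\cap\mathcal H_2\subset\mathcal Z_{12},\qquad|\mathcal H_1\cap\mathcal H_2|\le\mathcal I+27|\mathcal Z_{12}|. \tag{14}$$

Such a component next to $Z\in\Gamma_1$ has at least $\frac12\operatorname{dist}(Z,\Gamma_2)$ blocks. Summing over families of disjoint components gives $\mathbb E[e^{a|\mathcal Z_{12}|}\mid\Gamma_1,\Gamma_2]\le e^{C_a\varepsilon\mathcal I}$ for fixed $a$ and small $\varepsilon$. By (13),

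$$\mathbb E\,e^{a|\mathcal Z_{12}|+a\mathcal I/n_*}\longrightarrow1\qquad(\varepsilon\to0,\ M\to\infty). \tag{15}$$

*Two opposite currents.* If $X=X_0,\dots,X_k=Y$ is the detour for $\Gamma$ and $D(j)$, define the array

$$J(\Gamma,j)=\sum_{i=1}^k\big(1_{X_iX_i}-1_{X_{i-1}X_i}\big).$$

Adding it leaves the column sums unchanged and moves one unit of row sum from $X$ to $Y$. For $j$ with sums $(\mathbf s,\mathbf e)$, set

$$A^\pm(j)=\mathbb E_\Gamma\sum_{j'\ge0}\mathbf 1\{j'=j\pm J(\Gamma,j')\}\,\frac{w(j')}{w(j)} ,$$

omitting terms without a detour.

Given $\Gamma$, the array $j'$ determines $j$. Also $j'_{YY}\ge1$, so $w(j')\le w(j'-1_{YY})$. Thus $\mathbb E[A^+\mid\mathcal F]$ is at most the ratio in (12). The same holds for $A^-$ with $X$ and $Y$ exchanged. With $Z=A^+A^-$, we obtain

$$w_0\,\mathbb E\,G(X,Y)\ge\tfrac12\,\mathbb E(A^++A^-)\ge\mathbb E\sqrt Z. \tag{16}$$

The product is useful because the two currents together preserve all row and column sums. Its moments can therefore be evaluated in the original law (11).

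**Lemma 8.** *For large $M$ and small $\varepsilon$, $\mathbb EZ^2\le2$ and $\mathbb EZ\ge\frac12$.*

*Proof.* Expand $Z^2$ using four independent routes and arrays $j_i=j+J_i$, $i=1,\dots,4$. Here $J_i=\pm J(\Gamma_i,j_i)$, with two signs of each kind. The array $j_0=j+\sum_iJ_i$ is nonnegative and has sums $(\mathbf s,\mathbf e)$. Change the summation variable from $j$ to $j_0$. Relative to $w(j_0)$, each term has weight

$$\frac{w(j_1)w(j_2)w(j_3)w(j_4)}{w(j)^3\,w(j_0)}. \tag{17}$$

An entry changed by at most one $J_i$ contributes exactly one to (17). Every other entry is at least $n_*-3$ in all six arrays, and contributes $1+O(1/n_*)$.

Compute $D^+$ and the hulls from $j_0$. Since $j_i=j_0-\sum_{k\ne i}J_k$, we have $D(j_i)\subset D^+$, so the $i$th detour lies in $\mathcal H_i$. Hence (17) is at most $\exp(Cn_*^{-1}\sum_{i<k}|\mathcal H_i\cap\mathcal H_k|)$.

Next we count the terms with given $j_0$ and given routes. The array $J_i$ is determined by $D(j_i)\cap\mathcal H_i$. Membership of a block in $D(j_i)$ depends only on its own row. This set can therefore differ from $D(j_0)\cap\mathcal H_i$ only inside $\bigcup_{k\ne i}D^+\cap\mathcal H_i\cap\mathcal H_k$. By (14) there are at most $\prod_{i<k}4^{|\mathcal Z_{ik}|}$ terms. Hölder's inequality over the six pairs, with (14) and (15), gives $\mathbb EZ^2\le2$.

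For $\mathbb EZ$, make the same change of variables with two routes. Restrict to the event that $\mathcal Z_{12}$ is empty and both routes satisfy the detour conditions for $D^+(j_0)$. Its probability is arbitrarily close to one.

On this event take $J_1=J(\Gamma_1,j_0)$ and $J_2=-J(\Gamma_2,j_0)$. By (14), subtracting either array from $j_0$ does not change the clusters meeting the other route. This pair thus occurs in the expansion of $Z$. Its relative weight is

$$\frac{w(j_1)w(j_2)}{w(j)w(j_0)}\ge e^{-C\mathcal I/n_*}.$$

Together with (13), this gives $\mathbb EZ\ge\frac12$. ∎

*Proof of (c).* Fix $M$ as required by Lemma 8. Hölder's inequality gives $\mathbb E\sqrt Z\ge(\mathbb EZ)^{3/2}(\mathbb EZ^2)^{-1/2}\ge\frac14$. By (10) and (16), $\mathbb E\,G(X,Y)\ge c\xi^4$. The constant depends only on $m$ and $r$, since $\delta$ and $M$ do.

Since $K\ge E$ and all matrix elements of $e^{-\theta(K-E)}$ are nonnegative,

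$$\mathbb E\,\|a(\Lambda)\Psi\|^2\ge\sum_{X\ne Y}\mathbb E\,G(X,Y)\ge c\,\xi^4(V/B^3)^2\ge c\,pV^2 .$$

For $x\ne y$, positivity of $R_{xy}$ and $\Psi$ gives $t\langle b_x^\dagger b_y\rangle\ge\langle a_x^\dagger a_y\rangle$. The diagonal terms contribute only $O(V)$, and $\mathcal G$ has probability tending to one. This proves the lower bound.

For the upper bound, Lemma 4 with $K'=K$ gives, on $\mathcal G$,

$$t\langle b_x^\dagger b_y\rangle\le\sqrt{\langle d_x\rangle\langle d_y\rangle}+o(1)\le Cp\qquad(x\ne y).$$

Off $\mathcal G$, use $\mathcal C\le m$. ∎

In summary, the cooperation of disorder and interaction that Zhou and Das Sarma found on two sites produces true long-range order on the cubic lattice. For the couplings in (c), setting $\Delta=0$ gives a Mott insulator, and setting $U=0$ gives a state without long-range coherence. With both present the ground state is condensed, however small $t/U$ is made. The result concerns zero temperature and dilute two-valued disorder, and we have not computed numerical thresholds for $p$ and $U/t$. Positive temperature, superfluid stiffness, and the uniform disorder distribution used in Refs. [2,5] are not treated here.
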